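\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}
\newtheorem*{notation}{Notation}
\newtheorem*{claim}{Claim}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\e}{\varepsilon}
\newcommand{\U}{\mathcal{U}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cat}{{}^{\frown}}
\newcommand{\tn}[1]{\vert\!\vert\!\vert #1\vert\!\vert\!\vert}

\begin{document}
\title[The Namioka property of Rosenthal compacta]
{The Namioka property of separable Rosenthal compacta and their subspaces}
\author{Claude}
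\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed subspace $L$ of a separable Rosenthal
compactum has the Namioka property. More precisely, $C(L)$ admits an
equivalent locally uniformly rotund norm which is lower semicontinuous
for the pointwise topology. It follows that a separable Banach space
does not contain $\ell_{1}$ if and only if all $w^{*}$-compact subsets
of its bidual have the Namioka property. We also show that a compact
set of Baire-1 functions on the Cantor set need not embed into any
separable Rosenthal compactum.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction.}
The problem of finding points of joint continuity of a separately
continuous function goes back to R. Baire. In 1974 I. Namioka \cite{N}
proved that if $T$ is \v{C}ech-complete, $L$ is compact and
$\phi:T\times L\to\R$ is separately continuous, then there is a dense
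$G_{\delta}$ subset $G$ of $T$ such that $\phi$ is continuous at every
point of $G\times L$. M. Talagrand \cite{Ta} showed that this may fail
when $T$ is only a Baire space. A compact space $L$ for which the
conclusion holds with every Baire space $T$ is said to have the
\emph{Namioka property}. Valdivia compacta have it \cite{DG}, while
$\beta\N$ \cite{De} and certain scattered compacta built from trees
\cite{H} do not.

A \emph{Rosenthal compactum} is a space homeomorphic to a pointwise
compact set of Baire-1 functions on a Polish space. Such spaces share
many sequential properties with metrizable compacta \cite{BFT}. Among
them are the bidual balls of the separable Banach spaces not containing
$\ell_{1}$ \cite{OR}. A. Bouziad \cite{Bo} proved that the Helly space
has the Namioka property. I. Kortezov \cite{Ko} obtained the stronger
conclusion that $C(K)$ is $\sigma$-fragmentable in the pointwise
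topology, whenever the functions forming $K$ have only countably many
discontinuities. On the other hand S. Todorcevic \cite{To} found a
Rosenthal compactum without the Namioka property; see also \cite{KM}.
His space is not separable, and to our knowledge the separable case has
remained open.

The closest earlier result is due to R. Haydon, A. Molt\'o and
J. Orihuela \cite{HMO}. They proved that if $K$ is separable and
consists of functions with countably many discontinuities, then $C(K)$
has a pointwise lower semicontinuous locally uniformly rotund (LUR)
norm. Further work on this class is contained in \cite{MMOT},
\cite{MO}. The restriction on the discontinuities is a real one. By a
result of W. Marciszewski and R. Pol (see \cite[Theorem 4.1]{MP}), such
compacta can be represented on the Cantor set, and this is not true of
all separable Rosenthal compacta \cite{P}.

We remove this restriction, and we also allow passage to arbitrary
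closed subspaces, which in general are not separable.

\smallskip
{\bf Theorem A}. Every closed subspace of a separable Rosenthal
compactum has the Namioka property.
\smallskip

This is derived from the following more precise statement.

\smallskip
{\bf Theorem B}. Let $L$ be a closed subspace of a separable Rosenthal
compactum. Then $C(L)$ admits an equivalent LUR norm which is lower
semicontinuous for the topology of pointwise convergence on $L$.
\smallskip

In particular $C(L)$ is $\sigma$-fragmentable in the pointwise
topology, and its norm, weak and pointwise Borel sets coincide.
Theorem B includes the conjecture of \cite{HMO} that $C(K)$ has some
equivalent LUR norm for $K$ separable Rosenthal. That conjecture asks
for no semicontinuity, so it concerns the weak topology. Theorem A
depends on the pointwise topology, and this is where the main
difficulty lies. A function in the pointwise closure of a convex set
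can be approximated at finitely many points at a time, while infinitely
many points have to be controlled.

We overcome this with an exhaustion argument resembling the one by which S.A. Argyros,
A. Manoussakis and M. Petrakis \cite{AMP} proved that the James
function spaces $JF_{X}(\Omega)$ do not contain $\ell_{1}$. At a fixed
scale $\e$ they list, one after another, the thin regions on which a
bounded sequence concentrates. The contributions of $k$ regions add up
to at least $\e\Vert e_{1}+\dots+e_{k}\Vert_{X}$, so the list must
stop. In our proof the regions are replaced by ultrafilters along which
a compact family of functions fails to converge uniformly, and the
growth of $\Vert e_{1}+\dots+e_{k}\Vert_{X}$ is replaced by that of the
ordinals $\omega^{\gamma}\cdot k$. The family itself is obtained by
accumulating perturbations which are large in norm and small at
finitely many points, as in the treatment of the point of continuity
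property in \cite[Section 6]{AMP}. We also use the calculus of
derivations of A. Kechris and A. Louveau \cite{KL}, and the renorming
criterion of A. Molt\'o, J. Orihuela, S. Troyanski \cite{MOT} and
M. Raja \cite{Ra}.

The paper is arranged as follows.

In the first section we show that a failure of the renorming criterion
produces a compact family of functions with a product structure, which
we call a cube. The second section attaches derivations to a cube. The
third contains the exhaustion argument, which shows that cubes do not
exist. Theorems A and B are deduced in the fourth section.

The fifth section gives two applications. The first is a
characterization of the separable spaces not containing $\ell_{1}$.

\smallskip
{\bf Theorem C}. For a separable Banach space $X$ the following are
equivalent.
\begin{enumerate}
\item $X$ does not contain $\ell_{1}$.
\item Every $w^{*}$-compact subset of $X^{**}$ has the Namioka
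property.
\item Every quotient of $X^{*}$ admits an equivalent LUR norm.
\end{enumerate}

The second uses the non-separable case of our results. It answers a
question of E. Glasner and M. Megrelishvili \cite[Section 1.2]{GM}.

\smallskip
{\bf Proposition D}. There is a pointwise compact set of Baire-1
functions on the Cantor set which does not embed into any separable
Rosenthal compactum.
\smallskip

We close with two problems.

\section{The construction of a cube.}\label{scube}
In this section we reduce Theorem B to a statement about compact
families of continuous functions. All Banach spaces are real and all
compact spaces are Hausdorff. We need two facts about a Rosenthal
compactum $K$.
\begin{enumerate}
\item[(R1)] $K$ is a Fr\'echet space, i.e.\ every point in the closure
of a subset is the limit of a sequence from that subset
\cite[Theorem 3F]{BFT}.
\item[(R2)] If $D$ is a countable dense subset of $K$, then
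$\{f|_{D}:f\in C(K)\}$ is an analytic subset of $\R^{D}$ \cite{Go}.
\end{enumerate}

\begin{notation}
Until the end of Section~\ref{srenorm}, $K$ is a separable Rosenthal
compactum, $D$ is a countable dense subset of $K$, and $L$ is a
nonempty closed subset of $K$. We write $B$ for the closed unit ball of
$C(K)$ and $\Vert f\Vert_{L}=\sup_{t\in L}\vert f(t)\vert$. By (R2)
there is a surjection $\pi:\N^{\N}\to B$ such that
$\alpha\mapsto\pi(\alpha)(x)$ is continuous for each $x\in D$. For
$f\in B$ we fix $c(f)\in\N^{\N}$ with $\pi(c(f))=f$.

For each element of the unit ball of $C(L)$ we fix one extension in
$B$, and we denote by $B_{L}$ the set of these extensions. In
Sections~\ref{scube}--\ref{sexh} we also fix $\e>0$.
\end{notation}

\begin{definition}\label{ddent}
A set $A\subset B_{L}$ is \emph{$\e$-dented} if for every $f\in A$
there are a finitely supported signed measure $\mu$ on $L$ and a real
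$\alpha<\mu(f)$ such that $\Vert g-f\Vert_{L}\leq\e$ for all $g\in A$
with $\mu(g)>\alpha$. A subset of $B_{L}$ is \emph{large} if it is not
a countable union of $\e$-dented sets.
\end{definition}

Whenever a large set is split into countably many parts, one of the
parts is large.

\begin{notation}
Given positive integers $(r_{n})_{n\geq1}$ we set
$$
\Sigma_{n}=\{0,1,\ldots,r_{n}\},\qquad W=\prod_{n\geq1}\Sigma_{n},
\qquad o=(0,0,\ldots)\in W.
$$
The clopen sets $W_{n}=\{u\in W:u_{1}=\dots=u_{n}=0\}$, with $W_{0}=W$,
form a neighborhood basis at $o$. For $n\geq1$ and $a\in\Sigma_{n}$ let
$j_{n,a}:W_{n}\to W_{n-1}$ be the map which changes the $n$-th
coordinate to $a$. It is a homeomorphism onto a clopen set $W_{n,a}$,
and $j_{n,0}(u)=u$. Finally let
$$
P=\{(n,a):n\geq1,\ 1\leq a\leq r_{n}\},\qquad
P_{n}=\{(m,a)\in P:m>n\}.
$$
\end{notation}

\begin{definition}\label{dcube}
An \emph{$\e$-cube} consists of a sequence $(r_{n})_{n}$, points
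$(x_{p})_{p\in P}$ of $D$ and functions $(z_{u})_{u\in W}$ in $B$ with
the following properties.
\begin{enumerate}
\item[(C1)] For every $x\in D$ the map $u\mapsto z_{u}(x)$ is
continuous on $W$.
\item[(C2)] If $p=(n,a)\in P$ and $u\in W_{n,a}$, then
$\vert z_{u}(x_{p})-z_{o}(x_{p})\vert\geq\e$.
\item[(C3)] If $n\geq1$, $u\in W_{n}$ and $S\subset P_{n}$ has at most
$n$ elements, then there is a probability vector
$(\lambda_{a})_{a=1}^{r_{n}}$ such that
$$
\Bigl\vert\sum_{a=1}^{r_{n}}\lambda_{a}z_{j_{n,a}(u)}(x_{p})
-z_{u}(x_{p})\Bigr\vert\leq\frac{3}{n}\qquad\text{for all }p\in S.
$$
\end{enumerate}
\end{definition}

Thus a nonzero letter in the $n$-th place is always detected at a point
of level $n$. On the other hand, a suitable average of the nonzero
letters is almost invisible at any $n$ prescribed points of higher
level. In the next proof, fixing longer and longer parts of the codes
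$c(f)$ is the usual device of descriptive set theory for keeping limits
inside an analytic set.

\begin{proposition}\label{pcube}
If $B_{L}$ is large, then there exists an $\e$-cube.
\end{proposition}
\begin{proof}
We construct large sets $B_{L}=A_{0}\supset A_{1}\supset\ldots$,
integers $r_{n}$, points $x_{n,a}\in D$ for $1\leq a\leq r_{n}$, and
maps $e_{n,a}:A_{n}\to A_{n-1}$ for $a\in\Sigma_{n}$, where $e_{n,0}$
is the inclusion. For $w\in\Sigma_{1}\times\dots\times\Sigma_{n}$ we
write
$$
E_{w}=e_{1,w_{1}}\circ\dots\circ e_{n,w_{n}}:A_{n}\to A_{0},
$$
and for the empty word $E_{w}$ is the identity. We require the
following for every $n\geq1$.
\begin{enumerate}
\item[(a)] For $f\in A_{n}$ and $t_{1},\ldots,t_{n}\in L$ there is a
probability vector $(\lambda_{a})_{a=1}^{r_{n}}$ with
$\vert\sum_{a}\lambda_{a}e_{n,a}(f)(t_{i})-f(t_{i})\vert<1/n$ for all
$i\leq n$.
\item[(b)] $\vert e_{n,a}(f)(x_{n,a})-g(x_{n,a})\vert>\e$ for
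$f,g\in A_{n}$ and $1\leq a\leq r_{n}$.
\item[(c)] For $f\in A_{n}$ and $1\leq a\leq r_{n}$ there is $t\in L$
such that $\vert E_{w}(f)(x_{n,a})-E_{w}(f)(t)\vert<1/n$ for all
$w\in\Sigma_{1}\times\dots\times\Sigma_{n}$.
\item[(d)] For each $w\in\Sigma_{1}\times\dots\times\Sigma_{n}$, the
first $n$ terms of $c(E_{w}(f))$ do not depend on $f\in A_{n}$.
\end{enumerate}

Assume that the first $n-1$ steps have been made. Let $A'$ be the set
of all $f\in A_{n-1}$ such that $f|_{L}$ lies in the pointwise closure,
in $C(L)$, of
$$
\mathrm{co}\{g|_{L}:g\in A_{n-1},\ \Vert g-f\Vert_{L}>\e\}.
$$
The Hahn--Banach theorem for the pointwise topology shows that
$A_{n-1}\setminus A'$ is $\e$-dented. Hence $A'$ is large.

Fix $f\in A'$. For each $(t_{1},\ldots,t_{n})\in L^{n}$ some element of
the above convex hull differs from $f$ by less than $1/n$ at every
$t_{i}$. The same element serves for all nearby $n$-tuples. Since
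$L^{n}$ is compact, there are $f_{1},\ldots,f_{r}\in A_{n-1}$ with
$\Vert f_{a}-f\Vert_{L}>\e$ whose convex combinations serve for all
$n$-tuples. Put $f_{0}=f$.

For $1\leq a\leq r$ choose $t_{a}\in L$ with
$\vert f_{a}(t_{a})-f(t_{a})\vert>\e$. Next choose $x_{a}\in D$ so
close to $t_{a}$ that $\vert f_{a}(x_{a})-f(x_{a})\vert>\e$ and
$$
\vert E_{v}(f_{b})(x_{a})-E_{v}(f_{b})(t_{a})\vert<\frac1n
\qquad(v\in\Sigma_{1}\times\dots\times\Sigma_{n-1},\ 0\leq b\leq r).
$$
Choose also intervals $I_{a}\ni f(x_{a})$ and $J_{a}\ni f_{a}(x_{a})$,
with rational endpoints, at distance greater than $\e$ from each other.

We attach to $f$ the number $r$, the points $x_{a}$, the intervals
$I_{a},J_{a}$, and the first $n$ terms of all the sequences
$c(E_{v}(f_{b}))$. These data range over a countable set, so they are
constant on a large set $A_{n}\subset A'$. With $r_{n}=r$,
$x_{n,a}=x_{a}$ and $e_{n,a}(f)=f_{a}$, conditions (a)--(d) hold. This
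ends the induction.

Pick $g_{N}\in A_{N}$ for each $N$, and set $z_{u}^{N}=E_{u|N}(g_{N})$
for $u\in W$. If $n\leq N$, then $z_{u}^{N}\in E_{u|n}(A_{n})$. By (d),
the first $n$ terms of $c(z_{u}^{N})$ depend only on $u|n$, and not on
$N\geq n$. Therefore $\alpha_{u}=\lim_{N}c(z_{u}^{N})$ exists and is a
continuous function of $u$. We set $z_{u}=\pi(\alpha_{u})\in B$. Then
(C1) holds, and
\begin{equation}\label{elim}
z_{u}(x)=\lim_{N\to\infty}z_{u}^{N}(x)\qquad(u\in W,\ x\in D).
\end{equation}
If $u\in W_{n,a}$ and $N\geq n$, then $z_{u}^{N}\in e_{n,a}(A_{n})$ and
$z_{o}^{N}=g_{N}\in A_{n}$. So (b) and (\ref{elim}) give (C2).

It remains to check (C3). Let $n,u,S$ be as there, and let $N$ exceed
$n$ and the levels of all elements of $S$. Then $f=z_{u}^{N}$ belongs
to $A_{n}$, and $z^{N}_{j_{n,a}(u)}=e_{n,a}(f)$ for $a\in\Sigma_{n}$.
Consider $p=(m,b)\in S$. Since $m>n$, all the functions $e_{n,a}(f)$,
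$a\in\Sigma_{n}$, have the form $E_{w}(h)$ with
$w\in\Sigma_{1}\times\dots\times\Sigma_{m}$ and one and the same
$$
h=e_{m+1,u_{m+1}}\circ\dots\circ e_{N,u_{N}}(g_{N})\in A_{m}.
$$
By (c) there is $t_{p}\in L$ such that
$\vert e_{n,a}(f)(x_{p})-e_{n,a}(f)(t_{p})\vert<1/n$ for all
$a\in\Sigma_{n}$. Applying (a) to the points $t_{p}$, $p\in S$, we
obtain a probability vector $\lambda^{N}$ with
$$
\Bigl\vert\sum_{a=1}^{r_{n}}\lambda^{N}_{a}z^{N}_{j_{n,a}(u)}(x_{p})
-z^{N}_{u}(x_{p})\Bigr\vert<\frac3n\qquad(p\in S).
$$
By (\ref{elim}), any cluster point of $(\lambda^{N})_{N}$ satisfies
(C3).
\end{proof}

\section{Derivations along ultrafilters.}\label{sder}
Here we introduce the ordinal indices that will be added up in the
exhaustion argument.

\begin{definition}\label{dder}
A \emph{derivation} on a compact metric space $M$ is a map $\partial$
from the closed subsets of $M$ to the closed subsets of $M$ such that
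$$
\partial H\subset H\qquad\text{and}\qquad
\partial(H\cup H')=\partial H\cup\partial H'.
$$
Its iterates are defined by $\partial^{0}H=H$,
$\partial^{\alpha+1}H=\partial(\partial^{\alpha}H)$, and
$\partial^{\alpha}H=\bigcap_{\beta<\alpha}\partial^{\beta}H$ for limit
$\alpha$.
\end{definition}

Derivations are monotone, and their compositions and iterates are again
derivations. For limit iterates this follows from the identity
\begin{equation}\label{ecap}
\bigcap_{\beta}\ \bigcup_{i=1}^{m}H_{i,\beta}
=\bigcup_{i=1}^{m}\ \bigcap_{\beta}H_{i,\beta},
\end{equation}
which is valid when each family $(H_{i,\beta})_{\beta}$ is decreasing.
Since $\partial M=\partial V\cup\partial(M\setminus V)$ for clopen $V$,
we also have
\begin{equation}\label{eloc}
\partial V=V\cap\partial M\qquad\text{for every clopen }V\subset M.
\end{equation}
The next lemma is known, cf.\ \cite{KL}. We include its proof.

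\begin{lemma}\label{lKL}
Let $\partial,d_{1},\ldots,d_{m}$ be derivations on $M$ such that
$\partial H\subset\bigcup_{i}d_{i}H$ for all closed $H$. Then
$\partial^{\omega^{\gamma}}H\subset\bigcup_{i}d_{i}^{\omega^{\gamma}}H$
for every ordinal $\gamma$ and all closed $H$.
\end{lemma}
\begin{proof}
The case $\gamma=0$ is the hypothesis, and the limit case follows from
(\ref{ecap}). Assume the statement for $\gamma$ and let $k\in\N$. Then
$\partial^{\omega^{\gamma}\cdot mk}H$ is contained in the union of the
images of $H$ under all compositions of $mk$ maps chosen from
$d_{1}^{\omega^{\gamma}},\ldots,d_{m}^{\omega^{\gamma}}$. In each
composition some map occurs at least $k$ times, and deleting the other
factors can only enlarge the image. Hence
$\partial^{\omega^{\gamma}\cdot mk}H\subset
\bigcup_{i}d_{i}^{\omega^{\gamma}\cdot k}H$. Intersecting over $k$ and
using (\ref{ecap}) we get the statement for $\gamma+1$.
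\end{proof}

\begin{notation}
For the rest of this section and in the next one we fix an $\e$-cube.
By an \emph{ultrafilter} we always mean a free ultrafilter on $P$. It
contains every $P_{n}$, because $P\setminus P_{n}$ is finite. For an
ultrafilter $\U$ we set $t_{\U}=\lim_{\U}x_{p}\in K$.

An ultrafilter $\U$ and a family $(C_{p})_{p\in P}$ of arbitrary
subsets of $W$ define a map $d$ on the closed subsets of $W$ by
$$
dH=\bigl\{u\in H:\{p:V\cap H\cap C_{p}\neq\emptyset\}\in\U\
\text{ for every neighborhood }V\text{ of }u\bigr\}.
$$
The set $dH$ is closed. A finite union belongs to $\U$ only if one of
its terms does. Hence, by intersecting neighborhoods, we see that $d$
is a derivation. For the same reason, if
$C_{p}=C_{p}^{1}\cup\dots\cup C_{p}^{m}$ for all $p$ and $d_{i}$ is
defined by $\U$ and $(C_{p}^{i})_{p}$, then $dH=\bigcup_{i}d_{i}H$.

For $s\in\R$ we denote by $\partial_{\U,s}$ the derivation defined by
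$\U$ and the sets
$$
C_{p}=\{u\in W:\vert z_{u}(x_{p})-z_{u}(t_{\U})\vert\geq s\}.
$$
The sets $\partial_{\U,s}^{\alpha}H$ grow as $s$ decreases.
\end{notation}

\begin{lemma}\label{lstop}
For every ultrafilter $\U$ and every $s>0$ there is $\alpha<\omega_{1}$
with $\partial_{\U,s}^{\alpha}W=\emptyset$.
\end{lemma}
\begin{proof}
A strictly decreasing transfinite sequence of closed subsets of $W$ is
countable. So it suffices to show that $\partial_{\U,s}H\neq H$ for
each nonempty closed $H$. Suppose that $\partial_{\U,s}H=H$, and let
$(V_{m})_{m}$ be a basis of nonempty relatively open subsets of $H$.
With $C_{p}$ as above, the sets
$$
M_{k}=\{p\in P:V_{m}\cap C_{p}\neq\emptyset\text{ for all }m\leq k\}
$$
belong to $\U$. Hence $(t_{\U},0)$ lies in the closure of
$\{(x_{p},1/k):k\in\N,\ p\in M_{k}\}$ in $K\times[0,1]$. This product
is a Rosenthal compactum. By (R1) there are $k_{i}\to\infty$ and
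$p_{i}\in M_{k_{i}}$ with $x_{p_{i}}\to t_{\U}$.

The sets
$$
H_{N}=\{u\in H:\vert z_{u}(x_{p_{i}})-z_{u}(x_{p_{i'}})\vert\leq s/2
\text{ for all }i,i'\geq N\}
$$
are closed by (C1). They cover $H$, because each $z_{u}$ is continuous
on $K$. By Baire's theorem $V_{m}\subset H_{N}$ for some $m$ and $N$.
Letting $i'\to\infty$ we obtain $V_{m}\cap C_{p_{i}}=\emptyset$ for all
$i\geq N$. This is impossible once $k_{i}\geq m$.
\end{proof}

Condition (C3) involves only $n$ points. The following lemma shows that
it nevertheless controls $n/2$ transfinite iterates at once, provided
that their lengths are powers of $\omega$.

\begin{lemma}\label{ltransfer}
Let $l\geq0$ and $n\geq\max\{1,2l\}$. For $1\leq i\leq l$ let $\U_{i}$
be an ultrafilter, $\gamma_{i}$ an ordinal and $s_{i}\in\R$. Assume
that
$$
\partial_{\U_{1},s_{1}}^{\omega^{\gamma_{1}}}\circ\dots\circ
\partial_{\U_{l},s_{l}}^{\omega^{\gamma_{l}}}(W_{n})\neq\emptyset .
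$$
Then there are a probability vector $(\lambda_{a})_{a=1}^{r_{n}}$ and
numbers $s_{i,a}\in[0,2]$ such that
\begin{gather}
\sum_{a=1}^{r_{n}}\lambda_{a}s_{i,a}\geq s_{i}-\frac8n
\qquad(1\leq i\leq l),\label{emean}\\
\partial_{\U_{1},\,s_{1,a}-1/n}^{\omega^{\gamma_{1}}}\circ\dots\circ
\partial_{\U_{l},\,s_{l,a}-1/n}^{\omega^{\gamma_{l}}}(W_{n,a})
\neq\emptyset\qquad(1\leq a\leq r_{n}).\label{emove}
\end{gather}
\end{lemma}
\begin{proof}
Write $j_{a}=j_{n,a}$ and $t_{i}=t_{\U_{i}}$. For $u\in W_{n}$ and
$p\in P$ put
$$
\varphi_{i}(u,p)=\bigl(z_{j_{a}(u)}(x_{p})-z_{j_{a}(u)}(t_{i})
\bigr)_{a\in\Sigma_{n}}\in[-2,2]^{\Sigma_{n}}.
$$
The coordinate of this vector with index $0$ is
$z_{u}(x_{p})-z_{u}(t_{i})$. Partition $[-2,2]^{\Sigma_{n}}$ into
finitely many sets $Q$ of diameter at most $1/n$ in the maximum norm.
Let $d_{i,Q}$ be the derivation defined by $\U_{i}$ and the sets
$$
C_{p}^{i,Q}=\{u\in W_{n}:\varphi_{i}(u,p)\in Q,\
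\vert z_{u}(x_{p})-z_{u}(t_{i})\vert\geq s_{i}\}.
$$
For closed $H\subset W_{n}$ we have
$\partial_{\U_{i},s_{i}}H=\bigcup_{Q}d_{i,Q}H$. We apply
Lemma~\ref{lKL} on $W_{n}$ to each of the $l$ factors, and we use that
derivations commute with finite unions. This gives cells
$Q_{1},\ldots,Q_{l}$ such that the sets
$$
H_{l+1}=W_{n},\qquad
H_{i}=d_{i,Q_{i}}^{\omega^{\gamma_{i}}}H_{i+1}\quad(1\leq i\leq l)
$$
are all nonempty. Notice that $H_{i}\subset d_{i,Q_{i}}H_{i+1}$.

\begin{claim}
There are $u\in W_{n}$, indices $p_{i},p_{i}'\in P_{n}$ and vectors
$q_{i}=(q_{i,a})_{a\in\Sigma_{n}}\in Q_{i}$ with
$\vert q_{i,0}\vert\geq s_{i}$, such that for all $i\leq l$
\begin{equation}\label{epair}
\vert z_{j_{a}(u)}(x_{p_{i}})-z_{j_{a}(u)}(x_{p_{i}'})-q_{i,a}\vert
<\frac1n\qquad(a\in\Sigma_{n}).
\end{equation}
\end{claim}
\noindent{\it Proof of the Claim}. We choose open sets
$W_{n}=V_{1}\supset\dots\supset V_{l+1}$ with
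$V_{i}\cap H_{i}\neq\emptyset$. Suppose that $V_{i}$ is given. It meets
$d_{i,Q_{i}}H_{i+1}$, so there are $p_{i}\in P_{n}$ and
$v\in V_{i}\cap H_{i+1}\cap C_{p_{i}}^{i,Q_{i}}$. Set
$q_{i}=\varphi_{i}(v,p_{i})$. The finitely many functions
$z_{j_{a}(v)}$ are continuous at $t_{i}=\lim_{\U_{i}}x_{p}$. Hence
there is $p_{i}'\in P_{n}$ for which (\ref{epair}) holds with $u=v$. By
(C1) it continues to hold for all $u$ in an open neighborhood
$V_{i+1}\subset V_{i}$ of $v$. At the end, any $u\in V_{l+1}$ satisfies
the Claim.

\smallskip
Apply (C3) to this $u$ and to $S=\{p_{i},p_{i}':i\leq l\}$. The
resulting vector $\lambda$ satisfies, in view of (\ref{epair}),
$$
\Bigl\vert\sum_{a=1}^{r_{n}}\lambda_{a}q_{i,a}-q_{i,0}\Bigr\vert
\leq\frac{6}{n}+\frac{2}{n}\qquad(1\leq i\leq l).
$$
Thus (\ref{emean}) holds with $s_{i,a}=\vert q_{i,a}\vert$.

Fix now $1\leq a\leq r_{n}$. If $v\in C_{p}^{i,Q_{i}}$, then
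$\varphi_{i}(v,p)$ and $q_{i}$ lie in the same cell. Therefore
$$
\vert z_{j_{a}(v)}(x_{p})-z_{j_{a}(v)}(t_{i})\vert
\geq s_{i,a}-\frac1n .
$$
Since $j_{a}$ is a homeomorphism of $W_{n}$ onto $W_{n,a}$, it follows
that
$$
j_{a}(d_{i,Q_{i}}H)\subset\partial_{\U_{i},\,s_{i,a}-1/n}(j_{a}(H))
\qquad\text{for closed }H\subset W_{n}.
$$
By transfinite induction the same inclusion holds for all iterates.
Consequently the set in (\ref{emove}) contains $j_{a}(H_{1})$, which is
nonempty.
\end{proof}

\section{The non existence of cubes.}\label{sexh}
We now carry out the exhaustion. We build a transfinite list of
ultrafilters, and we enter each of them with the greatest order that is
compatible with the earlier entries. The cube always supplies one more
entry, whereas no entry can occur infinitely often.

\begin{notation}
A \emph{block} is a pair $(\U,\gamma)$, where $\U$ is an ultrafilter
and $\gamma<\omega_{1}$. A \emph{list} is a transfinite sequence
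$\bb=((\U_{\xi},\gamma_{\xi}))_{\xi<\eta}$ of blocks. For
$s\in\R^{\eta}$ and a finite set
$F=\{\xi_{1}>\dots>\xi_{l}\}\subset\eta$ we set
$$
\Delta_{F,s}=
\partial_{\U_{\xi_{1}},s_{\xi_{1}}}^{\omega^{\gamma_{\xi_{1}}}}
\circ\dots\circ
\partial_{\U_{\xi_{l}},s_{\xi_{l}}}^{\omega^{\gamma_{\xi_{l}}}}\,.
$$
So the earliest block acts first, and $\Delta_{\emptyset,s}$ is the
identity. The set $\Delta_{F,s}H$ can only grow when $H$ is enlarged,
when $F$ is reduced, or when the coordinates of $s$ in $F$ are lowered.
For $\delta\in\R$ we write $s-\delta=(s_{\xi}-\delta)_{\xi<\eta}$. The
symbol $\cat$ denotes concatenation.
\end{notation}

\begin{definition}\label{datt}
A vector $s\in[0,2]^{\eta}$ is \emph{attained} by the list $\bb$ if
$$
o\in\Delta_{F,s-\delta}W\qquad
\text{for every finite }F\subset\eta\text{ and every }\delta>0.
$$
It is \emph{extremal} for $\bb$ if, in addition, for each $\xi<\eta$
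the number $s_{\xi}$ is the largest $\tau\in[0,2]$ such that
$(s|\xi)\cat\tau$ is attained by $\bb|(\xi+1)$.
\end{definition}

Extremality allows us to remove the averages from
Lemma~\ref{ltransfer}.

\begin{lemma}\label{lconc}
Let $s$ be extremal for a list $\bb$ of length $\eta$. Then for every
finite $F\subset\eta$, $\delta>0$ and $N\in\N$ the set
$$
R(F,\delta,N)=\{(n,a)\in P_{N}:
\Delta_{F,s-\delta}W_{n,a}\neq\emptyset\}
$$
is nonempty.
\end{lemma}
\begin{proof}
Consider the pairs $(G,n)$, where $G\subset\eta$ is finite and
$n\geq\max\{1,2\,\#G\}$. They form a directed set under the
coordinatewise order. For each such pair, (\ref{eloc}) gives
$o\in\Delta_{G,s-1/n}W_{n}$. Lemma~\ref{ltransfer} then provides a
probability vector $(\lambda_{a})_{a=1}^{r_{n}}$ and vectors
$s^{a}\in[0,2]^{\eta}$, taken to be zero outside $G$, such that
\begin{equation}\label{enet}
\Delta_{G,s^{a}-1/n}W_{n,a}\neq\emptyset\quad(1\leq a\leq r_{n}),
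\qquad
\sum_{a}\lambda_{a}s^{a}_{\xi}\geq s_{\xi}-\frac9n\quad(\xi\in G).
\end{equation}
Let $\nu_{G,n}$ be the probability measure on the compact space
$[0,2]^{\eta}$ which puts mass $\lambda_{a}$ at $s^{a}$. Let $\nu$ be a
$w^{*}$-cluster point of the net $(\nu_{G,n})$. Then $\nu$ is a Radon
probability measure, and
\begin{equation}\label{ebary}
\int\sigma_{\xi}\,d\nu(\sigma)\geq s_{\xi}\qquad(\xi<\eta).
\end{equation}

Let $\sigma\in\operatorname{supp}\nu$, and let $F,\delta,N$ be given.
The open set
$$
O=\{\sigma'\in[0,2]^{\eta}:
\vert\sigma'_{\xi}-\sigma_{\xi}\vert<\delta/2\text{ for }\xi\in F\}
$$
has positive $\nu$-measure. So $\nu_{G,n}(O)>0$ for some $G\supset F$
and some $n>\max\{N,2/\delta\}$. One of the corresponding vectors
$s^{a}$ lies in $O$, and (\ref{enet}) gives
\begin{equation}\label{esupp}
\Delta_{F,\sigma-\delta}W_{n,a}\neq\emptyset
\qquad\text{for some }(n,a)\in P_{N}.
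\end{equation}
Since $W_{n,a}\subset W_{N}$, the closed set
$\Delta_{F,\sigma-\delta}W$ meets every $W_{N}$, and hence it contains
$o$. Thus every $\sigma\in\operatorname{supp}\nu$ is attained by $\bb$.

We show by induction on $\xi$ that $\sigma_{\xi}=s_{\xi}$ for all
$\sigma\in\operatorname{supp}\nu$. Suppose that $\sigma|\xi=s|\xi$ on
the support. Extremality yields $\sigma_{\xi}\leq s_{\xi}$ on the
support. Then (\ref{ebary}) and the continuity of the coordinate
function force equality there. Hence $\operatorname{supp}\nu=\{s\}$,
and (\ref{esupp}) with $\sigma=s$ is the assertion.
\end{proof}

Put $\theta=\e/3$. By (C2) we have $\e\leq2$, so $\theta\in(0,2]$.

\begin{lemma}\label{lnew}
Let $s$ be extremal for $\bb$. Then there is an ultrafilter $\U$ such
that $s\cat\theta$ is attained by $\bb\cat(\U,0)$.
\end{lemma}
\begin{proof}
The sets $R(F,\delta,N)$ are nonempty and downward directed, and
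$R(F,\delta,N)\subset P_{N}$. Hence they all belong to some free
ultrafilter $\U$. Put $t=t_{\U}$. Fix $F$ and $\delta$, and set
$H=\Delta_{F,s-\delta}W$, so that $o\in H$. It is enough to prove that
$o\in\partial_{\U,\theta}H$. In other words, given $N$, we have to find
a member of $\U$ each of whose elements $p$ satisfies
\begin{equation}\label{egoal}
\vert z_{u}(x_{p})-z_{u}(t)\vert\geq\e/3\qquad
\text{for some }u\in H\cap W_{N}.
\end{equation}
Since $z_{o}$ is continuous, the set
$M=\{p:\vert z_{o}(x_{p})-z_{o}(t)\vert<\e/12\}$ belongs to $\U$. There
are two cases.

\smallskip
\noindent{\it Case 1.} For some $N'\geq N$ we have
$\vert z_{u}(t)-z_{o}(t)\vert\leq\e/2$ for all $u\in H\cap W_{N'}$.

Let $p=(n,a)\in M\cap R(F,\delta,N')$. There is
$u\in H\cap W_{n,a}\subset H\cap W_{N'}$, and (C2) gives
$$
\vert z_{u}(x_{p})-z_{u}(t)\vert\geq\e-\frac{\e}{12}-\frac{\e}{2}
>\frac{\e}{3}.
$$

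\smallskip
\noindent{\it Case 2.} For every $N'\geq N$ there is
$u\in H\cap W_{N'}$ with $\vert z_{u}(t)-z_{o}(t)\vert>\e/2$.

Let $p\in M$. By (C1) there is $N'\geq N$ such that
$\vert z_{u}(x_{p})-z_{o}(x_{p})\vert<\e/12$ for all $u\in W_{N'}$. For
the element $u\in H\cap W_{N'}$ given by the assumption of this case,
$$
\vert z_{u}(x_{p})-z_{u}(t)\vert>\frac{\e}{2}-\frac{\e}{12}
-\frac{\e}{12}=\frac{\e}{3}.
$$
In both cases (\ref{egoal}) holds on a member of $\U$.
\end{proof}

\begin{theorem}\label{tnocube}
There is no $\e$-cube.
\end{theorem}
\begin{proof}
Assume that there is one, and keep the above notation. Let $\kappa$ be
a cardinal greater than the cardinality of the set of all blocks. We
construct a list $\bb$ of length $\kappa$ and a vector $s$, extremal
for $\bb$, such that for every $\eta<\kappa$
\begin{enumerate}
\item $s_{\eta}\geq\theta$,
\item $(s|\eta)\cat\theta$ is not attained by
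$(\bb|\eta)\cat(\U_{\eta},\gamma_{\eta}+1)$.
\end{enumerate}
Being attained is a condition on finite sets of indices, so extremality
is preserved at limit stages.

Suppose that $\bb|\eta$ and $s|\eta$ have been chosen. Let $\U_{\eta}$
be the ultrafilter given by Lemma~\ref{lnew}, and set
$$
\Gamma=\{\gamma<\omega_{1}:(s|\eta)\cat\theta\text{ is attained by }
(\bb|\eta)\cat(\U_{\eta},\gamma)\}.
$$
This is an initial segment of $\omega_{1}$ containing $0$. Every
$\gamma\in\Gamma$ satisfies
$o\in\partial_{\U_{\eta},\theta/2}^{\omega^{\gamma}}W$, so $\Gamma$ is
bounded in $\omega_{1}$ by Lemma~\ref{lstop}. It is also closed, since
$\partial^{\omega^{\gamma}}H=
\bigcap_{\gamma'<\gamma}\partial^{\omega^{\gamma'}}H$ for limit
$\gamma$. We set $\gamma_{\eta}=\max\Gamma$, which gives (2).

Consider now the set of $\tau\in[0,2]$ for which $(s|\eta)\cat\tau$ is
attained by $(\bb|\eta)\cat(\U_{\eta},\gamma_{\eta})$. It contains
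$\theta$. It also contains its supremum, because $\delta>0$ is
arbitrary in Definition~\ref{datt}. We let $s_{\eta}$ be this supremum.
Then (1) holds and $s|(\eta+1)$ is extremal, which completes the
recursion.

By the choice of $\kappa$, some block $(\U,\gamma)$ occupies infinitely
many places $\eta_{1}<\eta_{2}<\ldots$ of $\bb$. Let $F\subset\eta_{1}$
be finite, $\delta>0$ and $k\in\N$. Since $s$ is attained, (1) yields
$$
o\in\Delta_{F\cup\{\eta_{1},\ldots,\eta_{k}\},\,s-\delta}W
\subset\partial_{\U,\theta-\delta}^{\omega^{\gamma}\cdot k}
\bigl(\Delta_{F,s-\delta}W\bigr).
$$
Intersecting over $k$ we obtain
$o\in\partial_{\U,\theta-\delta}^{\omega^{\gamma+1}}
(\Delta_{F,s-\delta}W)$. As $F$ and $\delta$ were arbitrary,
$(s|\eta_{1})\cat\theta$ is attained by
$(\bb|\eta_{1})\cat(\U,\gamma+1)$. This contradicts (2).
\end{proof}

\section{Renorming and joint continuity.}\label{srenorm}
This section contains the proofs of Theorems A and B. By a
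\emph{pointwise half-space} of $C(L)$ we mean a set
$\{g:\mu(g)>\alpha\}$, where $\mu$ is a finitely supported signed
measure on $L$ and $\alpha\in\R$.

\begin{theorem}\label{tdec}
For every $\e>0$ the space $C(L)$ is the union of a sequence of sets
$Y_{n}$ with the following property. Each $f\in Y_{n}$ lies in a
pointwise half-space $H$ such that the norm diameter of $H\cap Y_{n}$
is less than $\e$.
\end{theorem}
\begin{proof}
Let $m\in\N$. By Proposition~\ref{pcube} and Theorem~\ref{tnocube},
applied with $\e/(3m)$, the set $B_{L}$ is a countable union of
$\e/(3m)$-dented sets. Restricting to $L$ and multiplying by $m$, we
get the required decomposition of the ball of radius $m$ in $C(L)$.
These balls cover $C(L)$.
\end{proof}

Recall that a norm $\tn{\cdot}$ is LUR if the conditions
$\tn{f_{i}}\to\tn{f}$ and $\tn{f_{i}+f}\to2\tn{f}$ imply
$\tn{f_{i}-f}\to0$. It makes no difference whether sequences or nets
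are used here.

\begin{proof}[Proof of Theorem B]
We use the following criterion, \cite{MOT}, \cite{Ra}; see also
\cite[Chapter 3]{MOTV}. Let $Y$ be a Banach space and $Z$ a norming
linear subspace of $Y^{*}$. Then $Y$ has an equivalent
$\sigma(Y,Z)$-lower semicontinuous LUR norm if and only if, for every
$\e>0$, we can write $Y=\bigcup_{n}Y_{n}$ so that each point of $Y_{n}$
lies in a $\sigma(Y,Z)$-open half-space $H$ with
$\operatorname{diam}(H\cap Y_{n})<\e$. Theorem~\ref{tdec} verifies this
condition for $Y=C(L)$ and $Z$ the space of finitely supported measures
on $L$.
\end{proof}

The passage from Theorem B to Theorem A is due to R. Deville and
G. Godefroy \cite{DG}. We recall the argument. Let $\tn{\cdot}$ be the
norm given by Theorem B. If a net $(f_{i})$ converges pointwise to $f$,
then $\liminf\tn{f_{i}+f}\geq2\tn{f}$. Hence
\begin{equation}\label{ekadec}
f_{i}\to f\text{ pointwise and }\tn{f_{i}}\to\tn{f}
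\quad\Longrightarrow\quad\Vert f_{i}-f\Vert_{\infty}\to0.
\end{equation}

\begin{proof}[Proof of Theorem A]
Let $T$ be a Baire space and $\phi:T\times L\to\R$ separately
continuous. The map $\Phi(y)=\phi(y,\cdot)$ is continuous from $T$ into
$C(L)$ with the pointwise topology. So $y\mapsto\tn{\Phi(y)}$ is a real
valued lower semicontinuous function on $T$. It is therefore continuous
at each point of a dense $G_{\delta}$ set $G$. By (\ref{ekadec}),
$\Phi$ is norm continuous at each point of $G$. Thus $\phi$ is
continuous at each point of $G\times L$.
\end{proof}

\begin{corollary}\label{cborel}
The space $C(L)$ with the pointwise topology is $\sigma$-fragmented by
the norm. The norm, weak and pointwise topologies of $C(L)$ have the
same Borel sets.
\end{corollary}
\begin{proof}
Every nonempty subset of a set $Y_{n}$ from Theorem~\ref{tdec} has a
nonempty relatively pointwise open subset of diameter less than $\e$.
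This is the first assertion.

For the second we follow G. Edgar \cite{E}. Let $O$ be norm open. For
rationals $\alpha<\beta$ put
$S_{\alpha,\beta}=\{f:\alpha<\tn{f}<\beta\}$, which is a pointwise
Borel set. Let $V_{\alpha,\beta}$ be the union of all pointwise open
sets $V$ with $V\cap S_{\alpha,\beta}\subset O$. By (\ref{ekadec}) we
have
$O=\bigcup_{\alpha<\beta}(V_{\alpha,\beta}\cap S_{\alpha,\beta})$.
\end{proof}

\section{Spaces not containing $\ell_{1}$ and admissible compacta.}
\label{sappl}
We turn to the two applications announced in the introduction.

\begin{proof}[Proof of Theorem C]
Assume (1). By the Odell--Rosenthal theorem \cite{OR},
$(B_{X^{**}},w^{*})$ is a compact set of Baire-1 functions on the
compact metrizable space $(B_{X^{*}},w^{*})$. It is separable by
Goldstine's theorem. Every $w^{*}$-compact subset of $X^{**}$ is
bounded, so Theorem A gives (2). If $N$ is a closed subspace of
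$X^{*}$, then $X^{*}/N$ embeds isometrically into $C(L)$, where
$L=(N^{\perp}\cap B_{X^{**}},w^{*})$. Thus Theorem B gives (3).

Conversely, let $J:\ell_{1}\to X$ be an isomorphic embedding. Then
$J^{**}$ is injective and $w^{*}$-continuous, and the $w^{*}$-closure
of the unit vector basis in $\ell_{1}^{**}$ is homeomorphic to
$\beta\N$. Since $\beta\N$ fails the Namioka property \cite{De}, (2) is
false. Moreover $J^{*}$ maps $X^{*}$ onto $\ell_{\infty}$, which has no
equivalent LUR norm \cite[Section II.7]{DGZ}. Hence (3) is false too.
\end{proof}

\begin{remark}
By \cite[Theorem A]{AMP}, Theorem C applies to all the spaces
$JF_{X}(\Omega)$, with $\Omega$ a bounded open subset of $\R^{d}$ and
$X$ a reflexive space with a $1$-symmetric basis. For $d>1$ the dual of
such a space has no reflexive quotient by a separable subspace
\cite[Proposition C]{AMP}. So the three-space argument through such a
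quotient, which handles the dual of the classical James function space,
is not available there.
\end{remark}

Following \cite{GM}, a compact space is \emph{strongly Rosenthal} if it
embeds into the Baire-1 functions on a compact metrizable space $M$. It
is \emph{admissible} if, for some such $M$, it embeds into the
pointwise closure of a bounded subset of $C(M)$, and this closure
consists of Baire-1 functions. It is asked in \cite{GM} whether the two
classes coincide. Since $C(M)$ is separable, every admissible compactum
is a closed subspace of a separable Rosenthal compactum. Proposition D
therefore gives a negative answer.

The space we use is of the kind introduced in \cite{To}, and the
diagonal argument is the one familiar from trees, cf.\ \cite{H},
\cite{KM}. The new ingredient is Theorem~\ref{tdec}.

\begin{proof}[Proof of Proposition D]
We identify the Cantor set with $2^{\Q}$, and we write
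$t\sqsubseteq x$ if $t$ is an initial segment of $x\subset\Q$. Let
$\mathcal{T}$ be the set of well-ordered subsets of $\Q$. For
$t\in\mathcal{T}$ let $h_{t}$ be the characteristic function of the
closed set $\{x\in2^{\Q}:t\sqsubseteq x\}$. Then
$$
L=\{h_{t}:t\in\mathcal{T}\}\cup\{0\}
$$
consists of Baire-1 functions.

We first check that $L$ is pointwise compact. Let $h$ be the pointwise
limit of $(h_{t})_{t}$ along an ultrafilter $\mathcal{V}$ on the set
$\mathcal{T}$, and suppose that $h(x_{0})=1$ for some $x_{0}$. The
well-ordered initial segments of $x_{0}$ form a well-ordered chain with
a greatest element. Let $s$ be the least element of this chain with
$\{t:t\sqsubseteq s\}\in\mathcal{V}$. Clearly $h\geq h_{s}$. If
$h(x)=1$, the greatest common initial segment $s'$ of $s$ and $x$
satisfies $\{t:t\sqsubseteq s'\}\in\mathcal{V}$. So $s'=s$, that is,
$s\sqsubseteq x$. Hence $h=h_{s}$.

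For $t\in\mathcal{T}$ let $f_{t}\in C(L)$ be the evaluation at $t$.
Thus $f_{t}(0)=0$, and $f_{t}(h_{s})=1$ exactly when $s\sqsubseteq t$.
These functions are at distance $1$ from each other. Suppose that $L$
embeds into a separable Rosenthal compactum. Theorem~\ref{tdec} then
gives $\mathcal{T}=\bigcup_{n\geq1}\mathcal{T}_{n}$, where each set
$\{f_{t}:t\in\mathcal{T}_{n}\}$ is discrete in the pointwise topology.

We choose $t_{0}\sqsubseteq t_{1}\sqsubseteq\ldots$ in $\mathcal{T}$
and reals $\rho_{0}>\rho_{1}>\ldots$ with $\sup t_{n}<\rho_{n}$, so
that for $n\geq1$ the set
$$
\mathcal{C}_{n}=\{t\in\mathcal{T}:t_{n}\sqsubseteq t,\
\sup t<\rho_{n}\}
$$
is disjoint from $\mathcal{T}_{n}$. Start with $t_{0}=\{0\}$ and
$\rho_{0}=1$. If $\mathcal{C}_{n-1}$ misses $\mathcal{T}_{n}$, put
$t_{n}=t_{n-1}$. Otherwise pick
$s\in\mathcal{C}_{n-1}\cap\mathcal{T}_{n}$. There are
$s_{1},\ldots,s_{k}\in\mathcal{T}$ such that no other $f_{t}$ with
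$t\in\mathcal{T}_{n}$ agrees with $f_{s}$ at
$h_{s_{1}},\ldots,h_{s_{k}}$. Choose a rational
$q\in(\sup s,\rho_{n-1})$ such that $t_{n}=s\cup\{q\}$ is not an
initial segment of any $s_{i}$. For every $t\sqsupseteq t_{n}$ the
function $f_{t}$ agrees with $f_{s}$ at all the points $h_{s_{i}}$, so
$t\notin\mathcal{T}_{n}$. In either case we take any
$\rho_{n}\in(\sup t_{n},\rho_{n-1})$.

The union of the sets $t_{n}$ is well-ordered, and its supremum is at
most $\rho_{n+1}<\rho_{n}$ for every $n$. It thus belongs to every
$\mathcal{C}_{n}$, and hence to no $\mathcal{T}_{n}$. This is a
contradiction.
\end{proof}

\section{Remarks and Problems.}
Theorems A and B extend to every Hausdorff continuous image $L'$ of a
closed subspace $L$ of a separable Rosenthal compactum. Indeed, the
natural embedding of $C(L')$ into $C(L)$ is an isometry and also a
homeomorphism onto its range for the pointwise topologies. We mention
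two questions that our method leaves open.

\begin{problem}
Is there an internal description of the Rosenthal compacta that embed
into a separable one?
\end{problem}
\begin{remark}
By Theorem A, a necessary condition is that all closed subspaces have
the Namioka property. Proposition D shows that a representation on the
Cantor set is not sufficient, even by characteristic functions of
closed sets.
\end{remark}

\begin{problem}
Let $X$ be a weakly compactly generated Banach space not containing
$\ell_{1}$. Does $(B_{X^{**}},w^{*})$ have the Namioka property?
\end{problem}
\begin{remark}
Separability is used in Proposition~\ref{pcube}, where the points
$x_{n,a}$ are made independent of the function $f$ and where (R2) is
applied. It is also needed for the appeal to (R1) in Lemma~\ref{lstop}.
\end{remark}

\end{document}
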